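\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\def\Z{\mathbb{Z}}
\def\bF{\mathbb{F}}
\def\Gm{\mathbb{G}_m}
\def\Ga{\mathbb{G}_a}
\def\cO{\mathcal{O}}
\def\sE{\mathscr{E}}
\def\sG{\mathscr{G}}
\def\m{\mathfrak{m}}
\def\H{\mathrm{H}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\GL{\mathrm{GL}}
\def\tr{\mathrm{tr}\,}
\def\pd{\partial}
\def\eps{\epsilon}
\def\ten{\otimes}
\def\git{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title{The singularities of character varieties and of moduli spaces of sheaves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
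\maketitle

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{GM}, Goldman and Millson showed that the representation variety of a compact K\"ahler group is cut out by quadrics near any variation of Hodge structure, and in \cite{Sim1} this was extended to all semisimple representations. For a surface group, the character variety therefore has the singularities of quiver varieties, and these are also the singularities of the moduli space of Higgs bundles (\cite{Sim2} Theorem 10.6). The same description holds for sheaves on a K3 surface, by the conjecture of \cite{KL} proved in \cite{BZ}; see also \cite{AS} and \cite{KS}. More generally, Kaledin's conjecture (\cite{Kal}), proved in \cite{XZG}, says that every symplectic singularity is formally a cone. All of this is in characteristic zero.

This paper settles the question of whether these descriptions survive in characteristic $p$. Small primes were known to cause trouble. For $p\le 5$, some rational double points are not quasi-homogeneous (\cite{Art}), and the additive and multiplicative preprojective algebras of a Dynkin quiver can differ (\cite{Kap}). The closest result for general $p$ is in \cite{PQ}, where torsion classes from \cite{Sch} are used to show that the $\bF_p$-cochains of a surface group of genus at least two are not formal, the first obstruction lying in degree $2p$. However, formality is only a sufficient condition for quadraticity. Its failure does not tell us that any representation scheme is non-quadratic, and it does not describe the singularities of the character variety.

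We study the points whose simple summands are pairwise non-isomorphic. The hull at such a point is built from a graph and a one-dimensional formal group. If the hull has a grading with positive weights, then the equations at the vertices of the graph can be made linear, and this yields a lift of Frobenius modulo $p^2$ on the space of flows. In Section \ref{flows} we show that the equations can always be made linear for small graphs, and that no such lift exists for large complete graphs.

It follows that quadraticity fails in every characteristic $p$, and that at these points it starts to fail when there are about $p$ summands. At a sum of $r$ distinct irreducible representations of a surface group, the representation scheme is quadratic if $r\le p+1$. If $r \ge p+\sqrt{8p}$, then neither it nor the character variety is even quasi-homogeneous (Corollary \ref{mainrep}). The analogue of Kaledin's conjecture is thus false for every $p$ (Corollary \ref{kaledin}). On every K3 surface of finite height, there are moduli spaces of sheaves with a singularity which is not quasi-homogeneous, and the completed local ring of that singularity determines the height (Corollary \ref{maink3}).

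\section{Flows with values in a formal group}\label{flows}

Fix an algebraically closed field $k$ of characteristic $p>0$, and a one-dimensional commutative formal group $F$ over $k$, of height $h$. Write $q=p^h$, allowing $q=\infty$. Since $F$ is determined by its height (\cite{Haz}), we may choose the coordinate so that $F$ is either the additive law, or the reduction of the law over $\Z_{(p)}$ with logarithm
$$
\log_F(z)=\sum_{i\ge 0} z^{q^i}/p^i.
$$
Then $F(x,y)\equiv x+y$ modulo terms of degree $\ge q$. We write $\Ga$ and $\Gm$ also for the corresponding formal groups; for the latter, $q=p$.

Unless stated otherwise, a graph $\Gamma=(V,E)$ is finite, connected and oriented, and may have loops and multiple edges. Its boundary map is $\pd:\Z^E\to \Z^V$.

\begin{definition}
A flow with values in an abelian group $G$ is an element $z\in G^E$ with $\pd z=0$. Let $\cO_F(\Gamma)$ pro-represent the functor sending an Artinian local $k$-algebra $R$ to the set of $F(R)$-valued flows. Write $\m$ for its maximal ideal, and $(z_e)\in \m^E$ for the universal flow. For any ring $\Lambda$, let $P_\Lambda(\Gamma)$ be the coordinate ring of the space of additive flows over $\Lambda$, with universal flow $(\zeta_e)$.
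\end{definition}

The values of a flow off a spanning tree can be chosen freely, and determine the rest. Thus $\cO_F(\Gamma)$ is a power series ring in $b_1(\Gamma)$ variables. Its associated graded ring is $P_k(\Gamma)$, and $\zeta_e$ is the linear part of $z_e$. From now on, $\pd$ is formed with ordinary addition unless $F$ is mentioned.

\begin{definition}
The pair $(\Gamma,F)$ is linearisable if there are $u_e\in 1+\m$ such that $uz=(u_ez_e)_e$ satisfies $\pd(uz)=0$. It is linearisable to order $n$ if this equation can be solved modulo $\m^{n+1}$.
\end{definition}

These conditions do not depend on the orientation, or on the coordinate on $F$. They pass to connected subgraphs, on setting the remaining $z_e$ to zero.

\begin{example}\label{planar}
Planar graphs are linearisable. Indeed, a flow is then given by $z_e=\phi_f-_F\phi_{f'}$, where $f,f'$ are the faces on the two sides of $e$, and this is $\phi_f-\phi_{f'}$ times an element of $1+\m$.
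\end{example}

\subsection{Graphs with few vertices}

The next lemma is a variant of the regularity bounds for logarithmic derivations in \cite{DS} and \cite{Sai}, and its proof uses the same idea of approximation.

\begin{lemma}\label{socle}
Let $P$ be a polynomial ring over $k$, let $\Gamma$ have $r$ vertices, and choose any linear forms $\zeta_e\in P$. Set
$$
M(\Gamma)=\Big\{f\in P^V : \sum_v f_v=0\Big\}\Big/\sum_e P\,\zeta_e\,\pd e,
$$
and let $H(\Gamma)\subset M(\Gamma)$ consist of the elements killed by a power of $P_{>0}$. Then $H(\Gamma)_n=0$ for all $n\ge r-1$.
\begin{proof}
We use induction on $r$ and on $\dim P$. If $r=1$, then $M=0$. If $r \ge 2$ and $P=k$, then $M$ lies in degree $0$. We may also assume that the $\zeta_e$, for $e$ not a loop, span $P_1$. Otherwise $M$ is extended from a smaller polynomial ring, and $H=0$.

Take a non-zero linear form $\lambda$ which is not a zero divisor on $M/H$. Then $H/\lambda H$ embeds in $M/\lambda M$, which is the module attached to $\Gamma$ over $P/\lambda$. By induction on $\dim P$, we get $H_n=\lambda H_{n-1}$ for $n\ge r-1$.

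For $e$ not a loop, the kernel of $M(\Gamma)\to M(\Gamma/e)$ is generated by $\pd e$, so is killed by $\zeta_e$. It contains $H_{n-1}$, since $H(\Gamma/e)_{n-1}=0$ by induction on $r$. As these $\zeta_e$ span $P_1$, we have $\lambda H_{n-1}=0$.
\end{proof}
\end{lemma}

\begin{theorem}\label{small}
If $\Gamma$ has $r\le q+1$ vertices, then $(\Gamma,F)$ is linearisable.
\begin{proof}
We may assume $q<\infty$, and use induction on $r$. A loop contributes a free variable to $\cO_F(\Gamma)$ and nothing to $\pd$, so we may assume that there are no loops and that $r\ge 2$.

Suppose that $\pd(uz)\equiv 0 \bmod \m^n$ for some $n\ge q$; this holds for $u=1$ and $n=q$. Let $\tau\in M(\Gamma)_n$ be the class of the degree $n$ part of $\pd(uz)$, where $P=P_k(\Gamma)$.

For any edge $e$ we have $\cO_F(\Gamma/e)=\cO_F(\Gamma)$, and $\Gamma/e$ has a linearisation $u'$. The map $\zeta_f\mapsto u'_fz_f$, for $f\ne e$, identifies this ring with the completion of $P$, and induces the identity on the associated graded ring. On $\Gamma/e$ it turns $\pd(uz)$ into $\sum_f (u_f/u'_f)\zeta_f\,\pd f$. Hence $\tau$ maps to $0$ in $M(\Gamma/e)$, and so $\zeta_e\tau=0$.

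This holds for every $e$, so $\tau\in H(\Gamma)_n$. Since $n\ge r-1$, Lemma \ref{socle} gives $\tau=0$. We can therefore change $u$ by elements of $\m^{n-1}$ to get $\pd(uz)\equiv 0\bmod \m^{n+1}$. These corrections converge.
\end{proof}
\end{theorem}

\subsection{Lifts of Frobenius}

Assume now that $q<\infty$, and set $\Lambda=\Z/p^2$. Write $K_r$ for the complete graph on $r$ vertices.

\begin{definition}
A Frobenius lift of degree $q$ on $\Gamma$ is a flow $w$ with values in $P_\Lambda(\Gamma)_q$, such that
$$
w_e\in(\zeta_e), \qquad w_e\equiv \zeta_e^q \bmod p \qquad \text{for all } e\in E.
$$
\end{definition}

The first condition ensures that Frobenius lifts restrict to subgraphs.

\begin{lemma}\label{tolift}
If $(\Gamma,F)$ is linearisable to order $q$, then $\Gamma$ has a Frobenius lift of degree $q$.
\begin{proof}
Take the values off a spanning tree as coordinates for both kinds of flow. The universal $F$-flow is then defined over $\Z_{(p)}$, and has the form $z=\zeta+z'+\cdots$, with $z'$ homogeneous of degree $q$ and the omitted terms of higher degree. The degree $q$ part of $\pd(\log_F z)=0$ reads
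$$
p\,\pd z'+\pd(\zeta^q)=0.
$$
If $u$ is a linearisation to order $q$, then its part $g$ of degree $q-1$ satisfies $\pd z'+\pd(g\zeta)=0$ over $k$. This is a linear system for $g$ with coefficients in $\bF_p$, so we may take $g$ over $\bF_p$. Then $w=\zeta^q-p\,g\zeta$ is a Frobenius lift.
\end{proof}
\end{lemma}

\begin{theorem}\label{large}
For $r$ sufficiently large in terms of $q$, the graph $K_r$ has no Frobenius lift of degree $q$.
\begin{proof}
Suppose not. Each $K_r$ has only finitely many lifts, so we can choose lifts on all the $K_r$ which are compatible with restriction. Call such a system $w$ a lift on $K_\infty$. It restricts to every finite subgraph $\Delta$, which in this proof need not be connected.

A wire in $\Delta$ is a simple directed path $\alpha$ whose interior vertices have valency two in $\Delta$. Orient its edges along the path. On $\Delta$, the $\zeta_e$ for $e\in\alpha$ then have a common value $y$, and the $w_e$ have a common value $w_\alpha$. If $\alpha$ lies on a cycle, then $y$ is a coordinate on the space of flows; otherwise $y=w_\alpha=0$. Say that $w$ has order $n$ if there is an $L\ge 1$ such that $y^n$ divides $w_\alpha$ for all wires of length $\ge L$, in all $\Delta$. Every lift has order $1$.

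Let $w$ have order $n\le q$. Take a finite subgraph $\Delta_0$, and a path $\alpha$ of length $\ge L$ with no edge or interior vertex in $\Delta_0$. Choose $\Delta\supset \Delta_0$ in which $\alpha$ is a wire lying on a cycle, and let
$$
g_\alpha\in P_\Lambda(\Delta_0)_{q-n}
$$
be the restriction of $w_\alpha/y^n$. Two choices of $\Delta$ can be compared in their union, so $g_\alpha$ is well defined. It is unchanged if $\alpha$ is replaced by a subpath of length $\ge L$.

Now let $\alpha_1,\alpha_2$ be such paths, disjoint from each other and from $\Delta_0$. Extend both by one edge, to end at a new vertex. From there, run a path $\alpha_3$ of length $L$ through new vertices, and join its end to the starting points of $\alpha_1$ and $\alpha_2$. The flows $y_1,y_2$ along $\alpha_1,\alpha_2$ are independent variables, and $w_{\alpha_1}+w_{\alpha_2}=w_{\alpha_3}$. Taking terms of degree $n$ in $y_1,y_2$ gives
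$$
g_{\alpha_1}y_1^n+g_{\alpha_2}y_2^n=g_{\alpha_3}(y_1+y_2)^n.
$$
Thus $g_{\alpha_1}=g_{\alpha_2}=g_{\alpha_3}$. Any two paths disjoint from $\Delta_0$ can be compared with a third disjoint from both, so they all give the same form $b$. These forms are compatible as $\Delta_0$ varies, and
$$
\binom{n}{i}b=0 \quad\text{ for } 0<i<n.
$$
Since $w_\alpha/y^n\equiv y^{q-n} \bmod p$, we have $b\equiv 0 \bmod p$ if $n<q$, and $b\equiv 1\bmod p$ if $n=q$.

The case $n=q$ is impossible, because $\binom{q}{q/p}$ is not divisible by $p^2$. If $n<q$, then $x\mapsto bx^n$ is additive, so $w-b\zeta^n$ is again a lift on $K_\infty$. It has order $n+1$. To see this, take a wire $\alpha$ of length $\ge L+2$ lying on a cycle of $\Delta$, and form $\Delta_0$ by removing its edges and interior vertices. The flows on $\Delta_0$ are the hyperplane $y=0$, and trimming the two ends of $\alpha$ shows that $g_\alpha=b$. By induction we reach a lift of order $q$, which is a contradiction.
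\end{proof}
\end{theorem}

In height one we can come close to the bound of Theorem \ref{small}. The last step of the proof uses the divided differential of a lift of Frobenius, as in \cite{DI}.

\begin{theorem}\label{heightone}
If $r\ge p-1+\lceil 2\sqrt{2p-1}\,\rceil$, then $K_r$ has no Frobenius lift of degree $p$.
\begin{proof}
Choose integers $1\le m\le p-1$ and $l\ge 3$ with
$$
m+l=\lceil 2\sqrt{2p-1}\,\rceil,\qquad ml\ge 2p-1.
$$
For $p=2$ take $(m,l)=(1,3)$, and for $p$ odd take $l-m\in\{0,1\}$. We may assume that $r=p-1+m+l$. Suppose that $w$ is a lift, and write $w_e=h_e\zeta_e$, so that $h_e\equiv\zeta_e^{p-1}\bmod p$.

\emph{Step 1: a family of flows.} Divide the vertices into $\Z/l=\{1,\ldots,l\}$ and a set $N=N'\sqcup N''$, with $|N'|=p-1$ and $|N''|=m$. Take variables $c$ and $a_{v,i}$, for $v\in N$ and $1\le i<l$, and set $a_{v,l}=0$. Consider the flow with values
$$
t_i=c+\sum_{v\in N}a_{v,i}\ \text{ on the edge } i\to i+1, \qquad a_{v,i}-a_{v,i-1}\ \text{ on the edge } v\to i,
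$$
and $0$ elsewhere. Evaluate each $h_e$ on this flow, and let $I_v$ be the ideal $(a_{v,i})_i$.

If a flow vanishes on all edges at a vertex $v$, then the $h_e$ for these edges take the same value on it. This follows by adding $\eps$ times a triangle through $v$, with $\eps^2=0$, and using $(\pd w)_v=0$. So for $v\in N$, the $h_e$ at $v$ have a common value $H_v$ modulo $I_v$, and $H_v\equiv 0\bmod p$. The edge from $u$ to $v$ shows that $H_u\equiv H_v$ modulo $I_u+I_v$. Since $|N|>p-1$, each monomial of degree $p-1$ lies outside some $I_v$. Hence there is a form $H\equiv 0\bmod p$, of degree $p-1$, with $H\equiv H_v \bmod I_v$ for all $v \in N$.

Pass to $R=\Lambda[c,a_{v,i}]/\sum_v I_v^2$. There, the value of $w$ on $v\to i$ is $(a_{v,i}-a_{v,i-1})H$. Setting $g_i=h_{i\to i+1}-H$, the equations $(\pd w)_i=0$ become
\begin{equation}\label{cycle}
t_1g_1=\cdots=t_lg_l, \qquad\text{where } g_i\equiv t_i^{p-1}\bmod p.
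\end{equation}

\emph{Step 2: averaging.} The group permuting $N'$ and $N''$ separately has order prime to $p$, and fixes the $t_i$. By averaging, we may assume that the $g_i$ in (\ref{cycle}) are invariant. Write $a_i=\sum_{v\in N'}a_{v,i}$ and $b_i=\sum_{v\in N''}a_{v,i}$, so that $t_i=c+a_i+b_i$. As $|N'|,|N''|<p$, the ring of invariants is
$$
Q/(a_1,\ldots,a_{l-1})^p, \qquad\text{where } Q=\Lambda[c,a_i,b_i]/(b_1,\ldots,b_{l-1})^{m+1}.
$$
The $g_i$ have degree $p-1$, so lift uniquely to $Q$. By (\ref{cycle}), the element $\phi_i=t_ig_i-t_lg_l$ of $Q$ is a form of degree $p$ in $a_1,\ldots,a_{l-1}$ alone. Since $b_i^p=0$ in $Q$, we have $\phi_i\equiv a_i^p\bmod p$.

Fix $1\le i<j\le l$, and consider the $\Lambda[a]$-algebra map $Q\to\Lambda[a]/(a_i-a_j)^{m+1}$ given by
$$
b_i\mapsto a_j-a_i,\qquad b_n\mapsto 0\ \ (n\ne i),\qquad c\mapsto -a_j.
$$
It kills $t_i$ and $t_j$, hence also $\phi_i-\phi_j$. Together with the congruence modulo $p$, this gives
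\begin{equation}\label{contact}
\phi_i-\phi_j\in (a_i-a_j)^p+p\,(a_i-a_j)^{m+1}\Lambda[a].
\end{equation}

\emph{Step 3: the Jacobian.} Write $\phi_i=a_i^p+p\psi_i$, and define one-forms over $\bF_p$ by
$$
\theta_i=d\phi_i/p=a_i^{p-1}da_i+d\psi_i,\qquad \theta_l=0.
$$
Let $\theta_1\wedge\cdots\wedge\theta_{l-1}=J\,da_1\wedge\cdots\wedge da_{l-1}$. This differs by an exact form from the product of the $a_i^{p-1}da_i$, so the coefficient of $(a_1\cdots a_{l-1})^{p-1}$ in $J$ is $1$. Thus $J$ is a non-zero form of degree $(l-1)(p-1)$.

By (\ref{contact}), $(a_i-a_j)^m$ divides $\theta_i-\theta_j$, and so divides $J$, for all $1\le i<j\le l$. Therefore $m\binom{l}{2}\le (l-1)(p-1)$. This says that $ml\le 2p-2$, contrary to our choice.
\end{proof}
\end{theorem}

\begin{definition}\label{rzero}
Set $r_0(p)=p-1+\lceil 2\sqrt{2p-1}\,\rceil$, which is less than $p+\sqrt{8p}$. For $p<q<\infty$, let $r_0(q)$ be any bound given by Theorem \ref{large}.
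\end{definition}

By Lemma \ref{tolift}, if $\Gamma$ contains $K_r$ with $r\ge r_0(q)$, then $(\Gamma,F)$ is not linearisable to order $q$.

\section{Hulls attached to graphs}

\subsection{Weights}

\begin{definition}
Let
$$
A_F(\Gamma)=\cO_F(\Gamma)[[x_e,y_e: e\in E]]/(x_ey_e-z_e).
$$
The torus $T=\Gm^V$ acts, with weight $\pd e$ on $x_e$ and $-\pd e$ on $y_e$. Set $B_F(\Gamma)=A_F(\Gamma)^T$. A ring is of type $A_F(\Gamma)$, or of type $B_F(\Gamma)$, if it is a power series ring over that ring in finitely many variables $s$.
\end{definition}

Thus $A_{\Ga}(\Gamma)$ is defined by the quadrics $\pd(xy)=0$, and $B_{\Ga}(\Gamma)$ is the completion at the origin of the quiver variety of $\Gamma$ with dimension vector $(1,\ldots,1)$.

\begin{definition}
A grading on a $k$-algebra is positive if it lies in non-negative degrees, with degree zero part $k$. A complete Noetherian local $k$-algebra $R$ is quasi-homogeneous if it is the completion of a positively graded algebra, and quadratic if it can be defined by homogeneous quadrics. Set
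$$
\nu(R)=\sup\{n : R/\m_R^n \text{ has a positive grading}\}.
$$
\end{definition}

A quadratic ring is quasi-homogeneous, and a quasi-homogeneous ring has $\nu=\infty$. Note that $\nu$ is an invariant of the abstract $k$-algebra: the gradings need not respect any group action.

Call a graph doubly complete if it has no loops, and any two vertices are joined by at least two edges.

\begin{theorem}\label{weights}
Let $\Gamma$ be doubly complete with $r$ vertices, and let $A$ and $B$ be of types $A_F(\Gamma)$ and $B_F(\Gamma)$.
\begin{enumerate}
\item If $r\le \max(q+1,4)$, then $A$ is of type $A_{\Ga}(\Gamma)$ and $B$ is of type $B_{\Ga}(\Gamma)$.
\item If $q<\infty$ and $r\ge r_0(q)$, then $\nu(A)=2q$ and $\nu(B)\in\{q,q+1\}$.
\end{enumerate}
\begin{proof}
In the first case there is a linearisation $u$, by Theorem \ref{small} or Example \ref{planar}. Then $z_e\mapsto u_ez_e$ defines an isomorphism $\cO_{\Ga}(\Gamma)\to\cO_F(\Gamma)$. It extends by $x_e\mapsto u_ex_e$, $y_e\mapsto y_e$ to a $T$-equivariant isomorphism $A_{\Ga}(\Gamma)\to A_F(\Gamma)$.

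In the second case, $\cO_F(\Gamma)$ and $\cO_{\Ga}(\Gamma)$ agree modulo $(z)^q$, compatibly with the $z_e$. Since $(z)^q$ lies in $\m_A^{2q}$ and in $\m_B^q$, we get $\nu(A)\ge 2q$ and $\nu(B)\ge q$.

For the upper bounds, let $D$ be $A/\m_A^{2q+1}$ or $B/\m_B^{q+2}$, and suppose that $D$ has a positive grading. The larger torus $\tilde T=\Gm^E$ acts on $D$, with weight $e$ on $x_e$ and $-e$ on $y_e$. The grading is a cocharacter of the linear algebraic group $\mathrm{Aut}(D)_{\mathrm{red}}$. Since maximal tori are conjugate, we may assume that it commutes with $\tilde T$. The $\tilde T$-weight spaces $D_\chi$ are then graded. Here $D_0$ is a quotient of $\cO=\cO_F(\Gamma)[[s]]$, and each $D_\chi$ is generated over $D_0$ by one monomial in $x,y$. The ideals $D_\chi D_{-\chi}$ of $D_0$ are homogeneous.

We claim that there is a positively graded quotient $R$ of $\cO$, which maps onto $\cO_F(\Gamma)/\m^{q+1}$ by $s\mapsto 0$, and in which every ideal $(z_e)$ is homogeneous. For $A$, take $R=D_0$, in which $(z_e)=D_eD_{-e}$. The map exists because a $\tilde T$-invariant monomial of degree $\ge 2q+1$ in $x,y$ lies in $(z)^{q+1}$.

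For $B$, every non-constant $T$-invariant monomial in $x,y$ has degree at least two, so $D_0=\cO/\m_{\cO}^{q+2}$. Take $R=\cO/\m_{\cO}^{q+1}$. Given $e$, choose a parallel edge $f$ and a sign such that $\chi=e\pm f$ has $\pd\chi=0$. Then $(z_ez_f)=D_\chi D_{-\chi}$ is homogeneous in $D_0$. As $r\ge 3$, the linear forms $\zeta_e,\zeta_f$ are independent. The grading action of $\Gm$ preserves the line spanned by their product, so by connectedness it preserves the line spanned by each. For $\lambda\in k^\times$, we have $\lambda(z_e)\lambda(z_f)\in (z_e)+\m_{\cO}^{q+2}$, and $\lambda(z_f)$ has order one in the regular ring $\cO/(z_e)$. Hence $\lambda(z_e)\in(z_e)+\m_{\cO}^{q+1}$, which proves the claim.

By Nakayama's lemma, $(z_e)\subset R$ has a homogeneous generator $u_ez_e$, and we may scale it so that $u_e\in 1+\m_R$. Fix a vertex $v$. Since $\Gamma-v$ is connected, the only linear relation among the classes $\zeta_e\in\m_R/\m_R^2$ of the edges at $v$ is $(\pd\zeta)_v=0$. These classes are homogeneous, and the relation involves all of them, so they have a common degree $d$. Thus $\pd(uz)_v$ is homogeneous of degree $d$. But $z$ is an $F$-flow, so
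$$
\pd(uz)_v\in\sum_{e \text{ at } v}\m_R\,u_ez_e,
$$
and this ideal lies in degrees $>d$. Therefore $\pd(uz)=0$ in $R$, and $(\Gamma,F)$ is linearisable to order $q$. This is impossible for $r\ge r_0(q)$.
\end{proof}
\end{theorem}

\subsection{Computing hulls}

We need two ways of recognising these rings. The first produces the multiplicative preprojective relation of \cite{CBS}. The method of successive approximation is the one used for Demushkin groups in \cite{Lab}; compare \cite{KS} for the additive relation in characteristic zero.

\begin{lemma}\label{normalform}
Let $\Pi$ be the completed path algebra over $k$ of a finite quiver, with idempotents $1_v$ and arrow ideal $J$. Take $\Phi\in 1+\sum_v 1_vJ^21_v$, and assume that:
\begin{enumerate}
\item $\det\Phi=1$ in every representation on finite free $k[\eps]/\eps^n$-modules in which the arrows act by multiples of $\eps$, for every $n$;
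\item the quadratic part of $\Phi$ is a non-degenerate element of $(J/J^2)^{\ten 2}$.
\end{enumerate}
Then $\Pi$ has free generators $x_e,y_e$, with $y_e$ opposite to $x_e$, such that
$$
\Phi=\prod_e(1+x_ey_e)(1+y_ex_e)^{-1}.
$$
\begin{proof}
First observe that the traces of distinct cyclic paths of a given length are linearly independent, even in characteristic $p$. Indeed, write such a path as $\gamma^j$, with $\gamma$ not a proper power. Take the representation with one basis vector for each position in $\gamma$, in which an arrow moves the positions where it occurs on by one step, and kills the others. On it, $\gamma^j$ has trace $1$, and the other cyclic paths of that length have trace $0$.

Now suppose that $\Psi\in 1+\sum_v 1_vJ^21_v$ also satisfies the first condition, and that $\Phi-\Psi\in J^n$ has degree $n$ part $\delta$. Comparing determinants modulo $\eps^{n+1}$ shows that $\tr\delta$ vanishes on all representations over $k$. Hence $\delta$ is a linear combination of differences between closed paths and their rotations.

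For $\Psi=1$, this says that the quadratic part of $\Phi$ is alternating. Being non-degenerate, it equals $\sum_e[x_e,y_e]$ for a suitable choice of arrows. Now let $\Psi$ be the product in the statement, which satisfies the first condition. If $\Phi\equiv\Psi\bmod J^n$ with $n\ge 3$, then
$$
\delta=\sum_e\big([f_e,y_e]+[x_e,g_e]\big),
$$
with $f_e,g_e$ of degree $n-1$ and parallel to $x_e,y_e$. Replacing $x_e,y_e$ by $x_e+f_e,\,y_e+g_e$ gives $\Phi\equiv\Psi\bmod J^{n+1}$, and the process converges.
\end{proof}
\end{lemma}

For the second, let $S$ be a K3 surface over $k$. By \cite{AM}, the functor $R\mapsto\H^2(S,1+\m_R\ten\cO_S)$ is a one-dimensional formal group, the formal Brauer group. Its height is the height of $S$.

\begin{lemma}\label{linsys}
Let $F$ be the formal Brauer group of $S$. Let $C=\bigcup_v C_v\subset S$ be a stable curve with smooth components and doubly complete dual graph $\Gamma$. Then the completed local ring $\cO$ of the linear system $|C|$ at $C$ is isomorphic to $\cO_F(\Gamma)[[s]]$, in such a way that the universal curve has equation $ab=z_e$ at the node $e$.
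\begin{proof}
Take an Artinian quotient $R$ of $\cO$, with curve $C_R$, and write $\sG=1+\m_R\ten\cO_S$. At a node $e$ from $v$ to $v'$, let $a_0,b_0$ be local equations for $C_v,C_{v'}$. They generate the maximal ideal of $\cO_{S,e}$. So the equation of $C_R$ can be written, one order at a time, as $ab-t_e$, where $a,b$ lift $a_0,b_0$ and $t_e\in\m_R$. We do this compatibly in $R$, obtaining $t_e\in\cO$.

Let $U$ be the complement in $S$ of the nodes on $C_v$. On $U$, the part of $C_R$ supported on $C_v$ is a relative Cartier divisor. Its difference from the constant deformation of $C_v$ gives a class in the first term of the exact sequence
$$
\H^1(U,\sG)\to\bigoplus_{e\in C_v}\H^2_e(S,\sG)\to\H^2(S,\sG)=F(R).
$$
Let $\beta_{v,e}\in F(R)$ be the image of its component at $e$. By exactness, the sum in $F$ of the $\beta_{v,e}$, for fixed $v$, is zero. Also $\beta_{v,e}+_F\beta_{v',e}=0$, because the sum of the two divisors extends over $e$. Thus $z_e=\beta_{v,e}$, for $v$ the source of $e$, is an $F$-flow. We obtain a map $\cO_F(\Gamma)\to\cO$.

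If $t_e=0$ in $R$, then the divisor extends over $e$ as $a=0$, so $z_e=0$. Hence $z_e\in t_e\cO$. On a tangent vector with $t_e=c\eps$, the component in $\H^2_e(S,\cO_S)\eps$ is $\pm c\eps/(a_0b_0)$. The image of $1/(a_0b_0)$ in $\H^2(S,\cO_S)$ is non-zero, since its pairing with a nowhere vanishing two-form is the residue at $e$. So $dz_e$ is a non-zero scalar times $dt_e$.

Finally, the tangent space of $|C|$ is $\H^0(C,\cO_C(C))\cong\H^0(C,\omega_C)$, and on it $dt_e$ is a non-zero scalar times the residue at $e$. The residues of sections of $\omega_C$ form an arbitrary $k$-valued flow. As every edge lies on a cycle, $dt_e\ne 0$. Hence $z_e$ is $t_e$ times a unit, which we absorb into $a$. Moreover the $dz_e$ span a space of dimension $b_1(\Gamma)$, so the regular ring $\cO$ is a power series ring over $\cO_F(\Gamma)$.
\end{proof}
\end{lemma}

\section{Structure of the moduli spaces}

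We use the slice theorem in characteristic $p$ (\cite{BR} Proposition 7.6; see also \cite{CKV} \S 2.1). For a reductive group acting on an affine variety, it gives an \'etale slice at any point whose orbit is closed and whose stabiliser is reduced and linearly reductive. The completed local ring of the quotient is then the ring of invariants of the stabiliser in the completed local ring of the slice. Our stabilisers will be tori.

\subsection{Character varieties}

Let $\pi$ be the fundamental group of a closed oriented surface of genus $g\ge 2$. Fix a representation $\rho:\pi\to\GL_n(k)$, whose underlying space $W=\bigoplus_{v\in V}W_v$ is a sum of $r$ pairwise non-isomorphic irreducible representations, of dimensions $n_v$. Let $\Gamma_\rho$ be the doubly complete graph on $V$ with $(2g-2)n_vn_{v'}$ edges between distinct vertices $v,v'$.

\begin{theorem}\label{rephull}
The completed local ring of the scheme $\Hom(\pi,\GL_n)$ at $\rho$ is of type $A_{\Gm}(\Gamma_\rho)$. That of the character variety $\Hom(\pi,\GL_n)\git\GL_n$ is of type $B_{\Gm}(\Gamma_\rho)$.
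\begin{proof}
Take the usual generators $\alpha_i,\beta_i$ of $\pi$. The cohomology $\H^*(\pi,\End\,W)$ is computed by a complex
$$
\End\,W\to(\End\,W)^{2g}\xrightarrow{d}\End\,W,
$$
which splits into blocks indexed by $V\times V$. Choose a complement $N$ to the coboundaries in the middle term, block by block. The stabiliser of $\rho$ is $T$, and $(1+N)\rho$ meets $\Hom(\pi,\GL_n)$ in a $T$-stable slice.

Let $\tilde\Pi$ be the completed path algebra whose arrows are coordinates on the blocks of $N$. The universal point of $(1+N)\rho$ gives units $\tilde\alpha_i,\tilde\beta_i$ in the algebra
$$
\bigoplus_{v,v'}\Hom(W_{v'},W_v)\ten 1_v\tilde\Pi 1_{v'}.
$$
Set $\tilde\Phi=\prod_i\tilde\alpha_i\tilde\beta_i\tilde\alpha_i^{-1}\tilde\beta_i^{-1}$. The linear part of $\tilde\Phi-1$ is $d|_N$. By Poincar\'e duality and Schur's lemma, its image consists of the matrices whose diagonal blocks have trace zero.

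Choose bases for the $W_v$, and let $\Phi_v$ be the first diagonal entry in the $v$th diagonal block of $\tilde\Phi$. The other $n^2-r$ entries of $\tilde\Phi-1$ have independent linear parts, so they form part of a system of free generators of $\tilde\Pi$. The quotient $\Pi$ by these entries is thus the completed path algebra on the dual of $\H^1(\pi,\End\,W)$. Over $\Pi$, the matrix $\tilde\Phi$ differs from the identity only in the entries $\Phi_v$, and these have no linear part.

The element $\Phi=\sum_v\Phi_v$ satisfies the hypotheses of Lemma \ref{normalform}. In a representation $\bigoplus U_v$ of $\Pi$, its determinant equals that of $\tilde\Phi$ on $\bigoplus W_v\ten U_v$, and $\tilde\Phi$ is a product of commutators. Its quadratic part is the trace of the primary obstruction. Up to sign, this is the pairing
$$
\H^1(\pi,\End\,W)\times\H^1(\pi,\End\,W)\xrightarrow{\cup}\H^2(\pi,\End\,W)\xrightarrow{\mathrm{tr}}k,
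$$
which is perfect.

The completed local ring of the slice is obtained by treating the arrows of $\Pi$ as commuting scalars, and imposing $\Phi_v=1$ for all $v$. Use the generators of Lemma \ref{normalform}. The factors coming from loops then cancel, so loops give free variables. The equations say that the remaining $x_ey_e$ form a flow for the law $x+y+xy$. For $v\ne v'$, the Euler characteristic gives $\dim\H^1(\pi,\Hom(W_{v'},W_v))=(2g-2)n_vn_{v'}$, so the graph is $\Gamma_\rho$. Every step is $T$-equivariant, and the slice theorem completes the proof.
\end{proof}
\end{theorem}

\begin{corollary}\label{mainrep}
Let $A$ and $B$ be the completed local rings at $\rho$ of the representation scheme and of the character variety.
\begin{enumerate}
\item If $r\le\max(p+1,4)$, then $A$ is quadratic, and $B$ is the completed local ring of a quiver variety, up to a smooth factor.
\item If $r\ge p-1+\lceil 2\sqrt{2p-1}\,\rceil$, then $\nu(A)=2p$ and $\nu(B)\in\{p,p+1\}$. In particular, neither ring is quasi-homogeneous.
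\end{enumerate}
\begin{proof}
Combine Theorems \ref{rephull} and \ref{weights}.
\end{proof}
\end{corollary}

\begin{example}
For $p=2$, the representation scheme is quadratic at $\rho$ if and only if $r\le 4$. For any $p$ and any $n\ge r_0(p)$, quadraticity fails at a sum of $n$ distinct characters of finite order. The image of such a representation is finite of order prime to $p$, and its stabiliser is a torus, so both are linearly reductive.
\end{example}

\begin{corollary}\label{kaledin}
In every characteristic $p$, there is a normal affine variety with a projective symplectic resolution, one of whose completed local rings is not quasi-homogeneous.
\begin{proof}
Take $\Gamma$ doubly complete on $r_0(p)$ vertices, and let $Z$ be the algebraic torus of multiplicative flows, with coordinates $1+z_e$. Define $X\subset Z\times\mathbb{A}^{2E}$ by $x_ey_e=z_e$. It is flat over $Z$ with integral generic fibre, so is an integral local complete intersection. It is smooth away from the loci $x_e=y_e=0$, which have codimension two. Hence $X$ and $Y=X\git T$ are normal. The completed local ring of $Y$ at the origin is $B_{\Gm}(\Gamma)$, to which Theorem \ref{weights} applies.

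The resolution is the usual one for multiplicative hypertoric varieties. The variety $X$ is a fibre of the multiplicative moment map for the form $\sum_e dx_e\wedge dy_e/(1+x_ey_e)$. At a point which is semistable for a general character of $T/\Gm$, the edges with $(x_e,y_e)\ne 0$ connect all the vertices. So $T/\Gm$ acts freely there, and the moment map is smooth. The quotient of the semistable locus is therefore smooth and symplectic. It is projective over $Y$, and maps isomorphically over the locus where no $z_e$ vanishes.
\end{proof}
\end{corollary}

\subsection{Sheaves on a K3 surface}

Let $S$, $F$, $C$ and $\Gamma$ be as in Lemma \ref{linsys}, where $S$ has height $h$ and $C$ has $r$ components. Choose line bundles $L_v$ on the $C_v$, and regard $\sE=\bigoplus_vL_v$ as a sheaf on $S$. Given a polarisation, $\sE$ is polystable whenever the $L_v$ have equal slopes. It then gives a closed orbit in the construction of the moduli space $M$ of semistable sheaves as a quotient (\cite{Lan}).

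\begin{theorem}\label{k3hull}
The hull of the deformation functor of $\sE$ is of type $A_F(\Gamma)$. If $\sE$ is polystable, then the completed local ring of $M$ at $\sE$ is of type $B_F(\Gamma)$.
\begin{proof}
The sheaf $\sE$ has a locally free resolution of length one. So a deformation over $R$ is a module over its Fitting support $C_R$, which is a relative Cartier divisor. Conversely, if $\sE$ is deformed as a sheaf on a given $C_R$, then its Fitting support agrees with $C_R$ away from the nodes, and hence everywhere. Since $\H^1(S,\cO_S)=0$, the curves $C_R$ all lie in $|C|$. The deformation functor of $\sE$ is thus obtained from that of the pair $(C,\sE)$ by base change, from the deformation space of the stable curve $C$ to the formal neighbourhood of $C$ in $|C|$.

Deformations of a nodal curve with a rank one torsion-free sheaf are described, in any characteristic, in \cite{CKV} \S\S 3--5 (summarised in Theorem A there). Let $t_e$ be the smoothing parameters of the nodes at which the sheaf is not locally free. The hull of the pair is obtained from that of the curve by adjoining variables $x_e,y_e$ with $x_ey_e=t_e$, and some free variables. The automorphism group $T$ of the sheaf acts on $x_e,y_e$ with weights $\pm\pd e$, and fixes the other variables.

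Our sheaf is not locally free at any node, so Lemma \ref{linsys} gives the first statement. The second follows from the slice theorem, since the completed slice in the Quot scheme is a $T$-equivariant hull, as in \cite{CKV} \S 6.
\end{proof}
\end{theorem}

\begin{corollary}\label{maink3}
Suppose that $\sE$ is polystable. Let $A$ be its hull, and $B$ the completed local ring of $M$ at $\sE$.
\begin{enumerate}
\item If $r\le p^h+1$, then $A$ is quadratic, and $B$ is the completed local ring of a quiver variety, up to a smooth factor.
\item If $h<\infty$ and $r\ge r_0(p^h)$, then neither $A$ nor $B$ is quasi-homogeneous. Each of these rings determines $h$: we have $\nu(A)=2p^h$, and $p^h$ is the largest power of $p$ not exceeding $\nu(B)$.
\end{enumerate}
\begin{proof}
Combine Theorems \ref{k3hull} and \ref{weights}, noting that $p^h+1<p^{h+1}$.
\end{proof}
\end{corollary}

\begin{example}
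Such sheaves exist on every K3 surface, for every $r$. Take general members $C_1,\ldots,C_r$ of a very ample linear system, and $L_v=\cO_{C_v}$. By Bertini's theorem the $C_v$ are smooth and their union is nodal, and any two meet in at least four points. If $S$ is ordinary, then the second part of the corollary applies whenever $r\ge p+\sqrt{8p}$.
\end{example}

\begin{remarks}\
\begin{enumerate}
\item \emph{Higgs bundles.} Let $X$ be a smooth projective curve of genus $g\ge 2$ over $k$. Take a sum of $n$ rank one Higgs bundles $(L_v,\omega_v)$ of degree zero, with the one-forms $\omega_v$ general. Its spectral curve in $T^*X$ is nodal, and the dual graph $\Gamma$ is the graph attached above to a sum of $n$ distinct characters. Away from the nodes, a deformation of this curve is the union of the graphs of meromorphic forms $\tilde\omega_v$. Set $\beta_{v,e}=\mathrm{Res}_e\,\tilde\omega_v$. At a node between $v$ and $v'$ the form $\tilde\omega_v+\tilde\omega_{v'}$ is regular, so by the residue theorem the $\beta_{v,e}$ give an additive flow. With this flow, the proofs of Lemma \ref{linsys} and Theorem \ref{k3hull} show that the Higgs moduli space has a singularity of type $B_{\Ga}(\Gamma)$, as it does in characteristic zero (\cite{MM}). So at general points of these corresponding strata, the Betti and Higgs singularities agree up to smooth factors if $n\le p+1$, and differ if $n\ge r_0(p)$.

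\item \emph{What is not proved.} For odd $p$, Corollary \ref{mainrep} does not cover the range $p+2\le r<r_0(p)$, so it locates the threshold only to within $\sqrt{8p}$. For $2\le h<\infty$ we have not made $r_0(p^h)$ explicit. The positive results concern only points with pairwise distinct summands, and quadraticity might fail in smaller rank at points where a summand is repeated.
\end{enumerate}
\end{remarks}

\newpage
\end{document}
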